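\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,tikz-cd,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\KSBA}{{\rm KSBA}}
\newcommand{\fr}{{\rm fr}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
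\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On wall-crossing from K-stability to KSBA stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, the K-moduli space of pairs $(X,(1-\epsilon)D)$ and the KSBA moduli space of pairs $(X,(1+\epsilon)D)$ are joined by finitely many wall crossings through projective good moduli spaces of log Calabi-Yau pairs. We also show that, from dimension three on, a single wall is not always enough.
\end{abstract}

\maketitle
\tableofcontents

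\section{Introduction}

Let $X$ be a $\bQ$-Fano variety and $D\sim_\bQ-K_X$ an effective $\bQ$-divisor. By the works \cite{ADL24,Zho23}, the K-moduli space of the pairs $(X,cD)$ changes at only finitely many walls as $c$ varies in $(0,1)$. For $c>1$ there is a parallel theory for KSBA moduli \cite{ABIP23,MZ23}. A motivation of \cite{ADL24,Zho23} is that wall crossing should lead all the way from GIT to KSBA moduli, and the missing step is the Calabi-Yau wall $c=1$.

The pairs on this wall form an algebraic stack \cite{ABB+23}, whose components need not be of finite type. An asymptotically good moduli space receiving morphisms from both sides is constructed in \cite{ABB+23} for plane curves and in \cite{BL24} for surface pairs; see also \cite{HM26} for quasimaps. Both \cite{ABB+23} and \cite{BL24} announce examples showing that this picture does not extend to higher dimension. What is expected there in \cite{BL24} is a common ample model of the Hodge line bundle, whose points are coarser than S-equivalence classes. In this paper we connect the two sides by good moduli spaces in every dimension, by breaking the wall $c=1$ into finitely many walls.

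We first fix the notation. Consider pairs $(X,D)$ of dimension $d$ and volume $D^d=V$ such that $rD$ is a Weil divisor, where $r>0$ is a fixed rational number. Those for which $(X,cD)$ is K-semistable for all $c<1$ close to $1$ are log canonical and form the K-moduli stack of the last chamber \cite[Section 5]{Zho23}. Let $\mM^K$ be any reduced closed substack of it on which the Hilbert function is constant, and let $M^K$ be its projective good moduli space. Let $\mM$ be the reduced closure of $\mM^K$ in the stack of boundary polarized Calabi-Yau pairs of \cite{ABB+23}. It contains $\mM^K$ as a dense open substack, and it contains the open substack
$$\mM^{\KSBA}:=\{(X,D)\in\mM\mid (X,(1+\epsilon)D)\text{ is slc for }0<\epsilon\ll1\}.$$

Fix a sufficiently divisible integer $m$. For a test configuration $\mT=(\mX,\mD)$ in $\mM$ of $(X,D)$, with natural compactification $\pi:(\bar\mX,\bar\mD)\to\bP^1$, put
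$$\kappa(\mT):=\frac{\bar\mD^{d+1}}{(d+1)V},\qquad \kappa_m(\mT):=\frac{\deg\pi_*\mO_{\bar\mX}(m\bar\mD)}{m\,h^0(X,mD)}.$$
These numbers are the degrees of $\bQ$-line bundles $\kappa,\kappa_m$ on $\mM$. We write $\Lambda_\theta:=\theta\kappa-(1-\theta)\kappa_m$, and we denote the Hodge line bundle by $\lambda$.

\begin{definition}
Let $0<\theta<1$ be rational. A pair $(X,D)\in\mM$ is \emph{$\theta$-semistable} if $\Lambda_\theta(\mT)\geq0$ for every test configuration $\mT$ of $(X,D)$ in $\mM$. We denote the locus of such pairs by $\mM_\theta$.
\end{definition}

For $\theta=\frac12$, the number $\Lambda_\theta(\mT)$ is a positive multiple of the Chow weight. Our main result is the following.

\begin{theorem}\label{main}
For every sufficiently large and divisible $m$, there are rational numbers $0=\theta_0<\theta_1<\dots<\theta_l<\theta_{l+1}=1$ such that the following hold.
\begin{enumerate}
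\item Each $\mM_\theta$ is an open substack of $\mM$ of finite type, with a projective good moduli space $M_\theta$. For rational $0<\epsilon\ll1$, the $\bQ$-line bundle $\lambda+\epsilon\Lambda_\theta$ descends to an ample one on $M_\theta$.
\item The stack $\mM_\theta$ is constant on each interval $(\theta_j,\theta_{j+1})$. For $1\leq j\leq l$ and $0<\epsilon\ll1$ there is a diagram
\begin{center}
\begin{tikzcd}
\mM_{\theta_j-\epsilon}\arrow[r,hook]\arrow[d]&\mM_{\theta_j}\arrow[d]&\mM_{\theta_j+\epsilon}\arrow[l,hook']\arrow[d]\\
M_{\theta_j-\epsilon}\arrow[r]&M_{\theta_j}&M_{\theta_j+\epsilon}\arrow[l]
\end{tikzcd}
\end{center}
with open immersions in the top row and projective morphisms in the bottom row.
\item For $\theta\in(\theta_l,1)$ we have $\mM_\theta=\mM^{\KSBA}$.
\item For $\theta\in(0,\theta_1)$ the stack $\mM_\theta$ is open in $\mM^K$, which gives a projective morphism $M_\theta\to M^K$.
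\item All these stacks contain the klt pairs of $\mM$, and the morphisms in (2) and (4) are isomorphisms over the locus of klt pairs.
\end{enumerate}
\end{theorem}

We thus obtain a finite chain
$$M^K\leftarrow M_{\theta_1-\epsilon}\to M_{\theta_1}\leftarrow\cdots\to M_{\theta_l}\leftarrow M_{\theta_l+\epsilon}=M^{\KSBA},$$
which consists of birational morphisms when the klt pairs are dense in $\mM$. No normalization is taken. The intermediate spaces may depend on $m$. For hypersurfaces of any dimension, this completes the passage from GIT to KSBA moduli (Corollary \ref{hyp}).

The chain cannot in general be replaced by a single wall, even for hypersurfaces.

\begin{theorem}\label{no wall}
Let $d\geq3$, let $k$ be sufficiently divisible, and let $\mM$ be the closure of the locus of pairs $(\bP^d,\frac1kH)$ with $H$ a smooth hypersurface of degree $k(d+1)$. Then no finite type open substack of $\mM$ containing both $\mM^K$ and $\mM^{\KSBA}$ admits a separated good moduli space.
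\end{theorem}

The example announced in \cite{ABB+23} concerns cones over abelian surfaces, and so it does not involve K-moduli of klt Fano varieties.

The strategy for Theorem \ref{main} is to construct a master space in the sense of \cite{Tha96}. In Section \ref{sec: master} we replace a small part of $D$ by a slightly larger multiple of a linear system in $|mD|$. The resulting objects are of log general type, so they are bounded and have a projective moduli space. In Section \ref{sec: walls} we identify its GIT quotients with the spaces $M_\theta$, which gives (1)--(3). K-stability is not a GIT condition on this space, and (4) needs a separate estimate, which we derive from reduced uniform K-stability in Section \ref{sec: first}. Theorem \ref{no wall} is proved in Section \ref{sec: hyp}.

\section{Preliminaries}

We work over $\bC$. We follow \cite{Kol23} for slc pairs, Mumford divisors and locally stable families, and \cite{Zho23} for K-stability and the invariants $A,S,T$ and $\beta=A-S$. The symbol $0\in C$ always denotes a pointed smooth curve, which we shrink freely, and $C^\circ=C\setminus0$.

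\subsection{Boundary polarized Calabi-Yau pairs}

A \emph{boundary polarized Calabi-Yau pair} is a connected projective slc pair $(X,D)$ such that $K_X+D\sim_\bQ0$ and $D$ is $\bQ$-Cartier and ample. As $\mM^K$ is bounded, we can fix $N$ such that $ND$ is integral and $N(K_X+D)\sim0$ for all of its points. Over a reduced base, a family in $\mM$ is a locally stable family $\pi:(\mX,\mD)\to S$ with fibers in $\mM$ such that $\mD$ is $\bQ$-Cartier and $N(K_{\mX/S}+\mD)\sim\pi^*(N\lambda)$ for a line bundle $N\lambda$ on $S$. A \emph{test configuration} always means a morphism $[\bA^1/\bG_m]\to\mM$.

For a DVR $R$ with uniformizer $t$, put
$${\rm ST}_R=[\operatorname{Spec}(R[x,y]/(xy-t))/\bG_m],\qquad\Theta_R=[\operatorname{Spec}R[x]/\bG_m],$$
where $x,y$ have weights $1,-1$.

\begin{theorem}[{\cite[Theorem 1.1]{ABB+23}}]\label{stack}
The stack $\mM$ is algebraic and locally of finite type, with affine diagonal. It is S-complete and $\Theta$-reductive: for $R$ essentially of finite type over $\bC$, a morphism to $\mM$ from the complement of the closed point of ${\rm ST}_R$ or $\Theta_R$ extends uniquely over that point.
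\end{theorem}

For $k>0$ divisible by $N$, the sheaf $\mO_\mX(k\mD)$ is flat and commutes with base change \cite[Section 3]{ABB+23}, and it has no higher cohomology on the fibers \cite{Fuj14}. Hence $\mR_k:=\pi_*\mO_\mX(k\mD)$ is a vector bundle on $\mM$. We view its sections as rational functions, so it has the distinguished section $1$. On each finite type open substack of $\mM$ we have the $\bQ$-line bundles
$$\kappa_k=\frac{\det\mR_k}{k\operatorname{rank}\mR_k},\qquad\kappa=\frac{\la\mD^{d+1}\ra}{(d+1)V},$$
where $\la\ \ra$ is the Deligne pairing.

Let $\gamma,\gamma'$ be two morphisms from $C$ to a stack, identified over $C^\circ$, and let $\mL$ be a $\bQ$-line bundle on the stack. We write $\mL(\gamma)-\mL(\gamma')$ for the number $e$ such that the identification over $C^\circ$ extends to $\gamma^*\mL=\gamma'^*\mL+e[0]$. The degree $\mL(\mT)$ on a compactified test configuration is this difference for $\mT$ and the trivial test configuration. It is also the order at $0$ of a nonzero $\bG_m$-invariant rational section of $\mL$ on $\bA^1$.

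\begin{lemma}\label{two limits}
Let $\gamma,\gamma':C\to\mM$ be identified over $C^\circ$, with families $(\mX,\mD)$ and $(\mX',\mD')$.
\begin{enumerate}
\item Every component of $\mX'_0$ is an lc place of $(\mX,\mD+\mX_0)$, and $\lambda(\gamma)-\lambda(\gamma')=0$.
\item There are test configurations $\mT$ of $\gamma(0)$ and $\mT'$ of $\gamma'(0)$ with the same central fiber such that $\mL(\mT)=\mL(\gamma')-\mL(\gamma)=-\mL(\mT')$ for every $\mL$.
\end{enumerate}
\end{lemma}

\begin{proof}
A generator of $N(K_\mX+\mD+\mX_0)$ has at most log poles along every divisor over $\mX$. Thus it is a section of $N(K_{\mX'}+\mD'+\mX_0')$, and by symmetry it is a generator. This gives (1).

For (2), glue $\gamma$ on $\{x\neq0\}$ to $\gamma'$ on $\{y\ne0\}$, and extend over ${\rm ST}_R$ with $R=\mO_{C,0}$. Let $\mT,\mT'$ be the restrictions to $\{y=0\}$ and $\{x=0\}$. We may assume that $\mL$ is a line bundle, with a generator $s$ of weight $e$ on ${\rm ST}_R$. Then $\gamma^*\mL$ and $\gamma'^*\mL$ are generated by the invariant sections $x^{-e}s$ and $y^es=t^ex^{-e}s$. All three numbers are therefore equal to $-e$.
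\end{proof}

In particular $\lambda(\mT)=0$ for every $\mT$. Moreover a klt pair has only the trivial test configuration, since $(X\times\bA^1,D\times\bA^1+X\times0)$ is then plt.

\subsection{Lc places}

Let $(X,D)\in\mM^K$. An \emph{lc place} of $(X,D)$ will mean a valuation $q\cdot\ord_E$ with $q\in\bQ_{\geq0}$ and $A_{X,D}(E)=0$, or the trivial valuation. We describe a filtration $\chi$ of the spaces $H^0(X,kD)$ by its order function, and set
$$\kappa_k(\chi)=\frac1{k\,h^0(X,kD)}\sum_i\chi(f_i),\qquad\kappa(\chi)=\lim_k\kappa_k(\chi),$$
where $\{f_i\}$ is a basis of $H^0(X,kD)$ adapted to $\chi$. A valuation gives a filtration by evaluation on rational functions.

Let $\mT$ be a test configuration of $(X,D)$. The components of its central fiber restrict to distinct lc places $v_1,\dots,v_s$. The filtration of $\mT$ is $\chi=\min_iv_i$, and $\kappa_k(\mT)=\kappa_k(\chi)$, $\kappa(\mT)=\kappa(\chi)$. Conversely, every $\bZ$-valued lc place comes from a test configuration with integral central fiber \cite[Lemma 2.8]{Zho23}. For any valuation $v$ of finite log discrepancy,
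\begin{equation}\label{beta}
\beta_{X,cD}(v)=cA_{X,D}(v)+(1-c)\beta_X(v).
\end{equation}
For an lc place we have $v(D)=A_X(v)$, and therefore $\kappa(v)=-\beta_X(v)\leq0$. The equality $\kappa(v)=0$ holds if and only if the associated central fiber lies in $\mM^K$, by \cite{LX14} and \cite[Lemma 3.1]{LWX21}.

\subsection{Results from moduli theory}

We will use the following known statements.

\begin{theorem}\label{known}
\leavevmode
\begin{enumerate}
\item {\rm(\cite{Bir23})} Consider projective slc pairs $(X,B)$ with $K_X+B\sim_\bQ0$, of fixed dimension and with coefficients in a fixed finite subset of $\bQ$. Let $H\geq0$ be an ample $\bQ$-Cartier integral divisor of fixed volume such that $(X,B+uH)$ is slc for some $u>0$. Then one $u>0$ works for all such data, and the couples $(X,\operatorname{Supp}(B+H))$ are bounded.
\item {\rm(\cite{KX20})} Let $(\mX^\circ,\Delta^\circ)\to C^\circ$ be a family of klt Calabi-Yau pairs and $\mH^\circ\geq0$ a horizontal relatively ample divisor. After a finite base change they extend to $\mX,\Delta,\mH$ over $C$ such that $K_\mX+\Delta\sim_{\bQ,C}0$, $\mH$ is $\bQ$-Cartier and relatively ample, and $(\mX,\Delta+u\mH+\mX_0)$ is lc for $0<u\ll1$.
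\item {\rm(\cite{KP17,PX17})} For a family $(\mY,\Delta)\to S$ of $n$-dimensional KSBA stable pairs of maximal variation over a normal projective variety, $\la(K_{\mY/S}+\Delta)^{n+1}\ra$ is nef and big.
\item {\rm(\cite[Theorem 5.6.1]{HL14})} Let $\mU\to U$ be a good moduli space of a finite type stack with affine diagonal, and $\mL$ a line bundle on $\mU$. The points all of whose test configurations in $\mU$ satisfy $\mL(\mT)\geq0$ form an open substack, which has a good moduli space projective over $U$.
\item {\rm(\cite{AHLH23})} Let $\mU\to U$ be as in (4). If $U$ is separated, then $\mU$ is S-complete. If $U$ is proper, then every morphism $C^\circ\to\mU$ extends over $0$ after a finite base change.
\end{enumerate}
\end{theorem}

\section{Projectivity of a master space}\label{sec: master}

Fix a multiple $m_0\geq2$ of $N$ such that, for every $(X,D)\in\mM^K$, the divisor $m_0D$ is very ample and $\bigoplus_jH^0(X,jm_0D)$ is generated in degree one. In this section and the next, $m$ is any positive multiple of $m_0$, and $\rho=\operatorname{rank}\mR_m$.

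By the ACC for log canonical thresholds \cite{HMX14}, we can fix a rational number $0<a<\frac12$ with the following property. Let $Y$ be $\bQ$-factorial of dimension $d+1$, let $F$ be a reduced divisor, and let $B\geq0$ with $NB$ integral. Then
\begin{equation}\label{acc}
(Y,(1-a)B+F)\text{ is lc}\ \Longrightarrow\ (Y,B+F)\text{ is lc}.
\end{equation}

Let $\mP\to\mM$ be the bundle of lines in $\mO\oplus\mR_m^{\oplus\rho}$, and let $\eta=\mO_\mP(1)$. A point of $\mP$ is a pair $(X,D)$ together with $[z:f_1:\dots:f_\rho]$, where $z\in\bC$ and $f_i\in H^0(X,mD)$. Let $f_0\in H^0(X,mD)$ be the constant function $z$. For $y\in\bC^{\rho+1}$, put $f_y=\sum_{i=0}^\rho y_if_i$ and $H_y=mD+\dv(f_y)$. The locus $\mP^\fr\subset\mP$ where $z\neq0$ and $f_1,\dots,f_\rho$ is a basis is the frame bundle of $\mR_m$.

\begin{definition}
Let $\mZ\subset\mP$ be the locus where, for some $y$ and some $u>0$, $H_y$ is a Mumford divisor and $(X,(1-a)D+\frac{a+u}{m}H_y)$ is slc.
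\end{definition}

Apply Theorem \ref{known}(1) with $B=(1-a)D+\frac amH_y$ and $H=H_y$. We get a rational number $0<\epsilon<a$ such that one can always take $u=\epsilon$, and any smaller $\epsilon$ will also do. Being slc is an open condition in $\bQ$-Gorenstein families. So $\mZ$ is open in $\mP$, and at a point of $\mZ$ the condition holds for general $y$. By the same theorem, $\mZ$ is of finite type. By Bertini's theorem, it contains the part $\mZ^\circ$ of $\mP^\fr$ lying over $\mM^K$, which is dense in $\mP$.

\begin{proposition}\label{proper}
The stack $\mZ$ is a proper Deligne-Mumford stack.
\end{proposition}

\begin{proof}
Suppose two morphisms $C\to\mZ$ are identified over $C^\circ$. For general $y$, both families $(\mX,(1-a)\mD+\frac{a+\epsilon}m\mH_y)$ are KSBA stable, since the log canonical divisor is $\bQ$-linearly equivalent over $C$ to $\epsilon\mD$. Thus the isomorphism extends over $0$. It matches the divisors $\mD$, and it matches the sections of $\mP$ because $\mP\to\mM$ is separated. Hence the diagonal of $\mZ$ is proper and affine, and $\mZ$ is a separated Deligne-Mumford stack.

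As $\mZ^\circ$ is dense, it remains to extend a morphism $C^\circ\to\mZ^\circ$ after a finite base change. Let it be given by $(\mX^\circ,\mD^\circ)$ and $f_0=1,f_1,\dots,f_\rho$. By Theorem \ref{known}(5), we may assume that the family has an extension $(\mY,\mD_\mY)$ in $\mM^K$. The pair $(\mY,\mD_\mY+\mY_0)$ has countably many lc places. So for very general $y$,
\begin{equation}\label{general}
w(f_y)=\min_iw(f_i)\quad\text{for every lc place $w$ of }(\mY,\mD_\mY+\mY_0).
\end{equation}
Fix such a $y$. After a further base change, Theorem \ref{known}(2) gives an extension $\mX$ with the following properties, where $\mD,\mH$ are the closures of $\mD^\circ,\mH_y^\circ$ and $\Delta=(1-a)\mD+\frac am\mH$. We have $K_\mX+\Delta\sim_{\bQ,C}0$, the divisor $\mH$ is relatively ample, and $(\mX,\Delta+u\mH+\mX_0)$ is lc for small $u>0$.

We claim that $K_\mX+\mD\sim_{\bQ,C}0$ and that $(\mX,\mD+\mX_0)$ is lc. The pair $(\mX,\Delta)$ is klt and $\mH$ is relatively ample, so $\mX$ is of Fano type over $C$. To prove the claim we may replace $\mX$ by a small $\bQ$-factorialization. We have $K_\mX+\mD\sim_\bQ F$ with $F$ supported on $\mX_0$. Run a $(-F)$-MMP over $C$ \cite{BCHM10}. It only modifies the central fiber, and it ends with a model $\mX'$ on which $-F'$ is relatively nef. By Zariski's lemma $F'\sim_{\bQ,C}0$. Every step is crepant for $K_\mX+\Delta+\mX_0$, so $(\mX',(1-a)\mD'+\mX'_0)$ is lc. By \eqref{acc}, $(\mX',\mD'+\mX_0')$ is lc. A contracted divisor would be a component of $\mX_0$. Its log discrepancy for $(\mX,\mD+\mX_0)$ is zero, and it would strictly decrease in this MMP, which is impossible. Hence $\mX\dashrightarrow\mX'$ is an isomorphism in codimension one, and the claim follows.

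On the original $\mX$, the claim gives $m\mD\sim_{\bQ,C}\mH$. So $\mD$ is $\bQ$-Cartier and relatively ample, and $(\mX,\mD)$ is a family in $\mM$. Let $E_j$ be the components of the reduced fiber $\mX_0$. Then
$$\mH=m\mD+\dv(f_y)-\sum_j\ord_{E_j}(f_y)E_j,$$
and so all the numbers $\ord_{E_j}(f_y)$ are equal to one integer $e$. By Lemma \ref{two limits}(1), each $E_j$ is an lc place of the base change of $(\mY,\mD_\mY+\mY_0)$, and hence it restricts to an lc place of that pair. By \eqref{general}, $\ord_{E_j}(f_i)\geq e$ for all $i,j$. If $t$ is a uniformizer, the $t^{-e}f_i$ are thus regular sections of $\mR_m$, and $t^{-e}f_y$ cuts out $\mH$. They define the required morphism $C\to\mZ$.
\end{proof}

For rational $0<\theta\leq1$ we put
$$b_\theta=\frac{a+\epsilon\theta}m\leq\frac12,\qquad\mA_\theta=\lambda+\epsilon\theta\kappa+b_\theta\eta.$$
In a family over $\mP$ we have $\mH_y\sim m\mD+\pi^*\eta$, so that
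\begin{equation}\label{log can}
K_{\mX/S}+(1-a)\mD+b_\theta\mH_y\sim_\bQ\epsilon\theta\mD+\pi^*(\lambda+b_\theta\eta).
\end{equation}
The Deligne self-pairing of this divisor is $(d+1)V(\epsilon\theta)^d\mA_\theta$.

\begin{proposition}\label{ample}
For $0<\theta\leq1$, $\mA_\theta$ is ample on the coarse moduli space $Z$ of $\mZ$.
\end{proposition}

\begin{proof}
A single $y$ need not work on all of $\mZ$, so we use all $y$ at once. Fix a smooth hypersurface $Q\subset\bP^\rho$ of degree $2\rho+4$. For a point of $\mZ$, let $\mathbf H\subset X\times\bP^\rho$ be the divisor of the section $\sum y_if_i$, and put
$$W=X\times\bP^\rho,\qquad\Delta_W=(1-a)D\times\bP^\rho+b_\theta\mathbf H+\tfrac12X\times Q.$$

We check that $(W,\Delta_W)$ is slc. Let $Y$ be a log resolution of the normalization of $X$ which also resolves the linear system $\{H_y\}$. Let $F$ be the fixed part of its pullback, and write $K_Y+B_Y$ for the pullback of $K_X+(1-a)D$. By the definition of $\mZ$, the snc divisor $B_Y+b_\theta F$ has coefficients at most $1$. The pullback of $\mathbf H$ is $F\times\bP^\rho+\mathbf H'$, where $\mathbf H'$ is smooth over $Y$. Thus $(Y\times\bP^\rho,(B_Y+b_\theta F)\times\bP^\rho)$ remains sub-lc after adding either $\mathbf H'$ or $Y\times Q$. Since $b_\theta\leq\frac12$, the assertion follows by convexity.

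We obtain a family of KSBA stable pairs over $\mZ$. Its relative log canonical divisor is the right side of \eqref{log can} plus $1+b_\theta$ times the hyperplane class of $\bP^\rho$. So its Deligne self-pairing is a positive multiple of $\mA_\theta$.

The isomorphism class of $(W,\Delta_W)$ determines the point of $\mZ$ up to countably many choices. Indeed, $W$ has countably many contractions onto projective varieties. Fix the two which are to be the projections. There are finitely many identifications of the second target with $\bP^\rho$ for which $\Delta_W\geq\frac12X\times Q$, because $Q$ has finitely many linear automorphisms. There are then finitely many choices of $D$ and $\mathbf H$, and $\mathbf H$ determines $[z:f_1:\dots:f_\rho]$.

Hence the family has maximal variation on every normal projective variety which maps to $\mZ$ and is generically finite onto its image in $Z$. We conclude by Theorem \ref{known}(3) and the Nakai-Moishezon criterion for algebraic spaces.
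\end{proof}

The next lemma is the minimizing property of KSBA limits found in \cite{WX14}. We include the proof in the form we need.

\begin{lemma}\label{minimize}
Let $\gamma:C\to\mP$ and $\gamma':C\to\mZ$ be identified over $C^\circ$, and suppose $z\neq0$ at $\gamma(0)$. Then $\mA_\theta(\gamma)-\mA_\theta(\gamma')\geq0$ for $0<\theta\leq1$. If equality holds, then $\gamma(0)\in\mZ$.
\end{lemma}

\begin{proof}
Take $y$ general. Since $z\neq0$, the divisor $\mH_y$ restricts to a Mumford divisor on the central fiber of $\gamma$. Let $L,L'$ be the divisors on the left side of \eqref{log can} for the two families $\mX,\mX'$. Both are relatively ample. Let $p,q$ be the morphisms to $\mX,\mX'$ from a common resolution of their normalizations. The divisor $E=p^*L-q^*L'$ is supported over $0$.

Put $\Delta'=(1-a)\mD'+b_\theta\mH'_y$. The coefficient in $E$ of a component of $\mX_0$ is its log discrepancy for the slc pair $(\mX',\Delta'+\mX'_0)$. So $p_*E\geq0$. As $-E$ is $p$-nef, the negativity lemma gives $E\geq0$. Therefore
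$$(d+1)V(\epsilon\theta)^d\big(\mA_\theta(\gamma)-\mA_\theta(\gamma')\big)=\sum_{i=0}^dE\cdot(p^*L)^i\cdot(q^*L')^{d-i}\geq0.$$
If equality holds, the term $i=0$ shows that $E$ is $q$-exceptional. It is also $q$-nef, so $E=0$. Then $(\mX,(1-a)\mD+b_\theta\mH_y+\mX_0)$ is slc, and $\gamma(0)\in\mZ$ by adjunction.
\end{proof}

\section{Walls for $\theta$-semistability}\label{sec: walls}

The group $G={\rm GL}_\rho$ acts on $\mP$ through $(f_1,\dots,f_\rho)$. It preserves $\mZ$, and $[\mP^\fr/G]=\mM$. The sections $z$ of $\eta$ and $\det f=f_1\wedge\dots\wedge f_\rho$ of $\det\mR_m+\rho\eta$ have $G$-invariant divisors. Put
$$B_\theta=\frac{a+\epsilon\theta-\epsilon(1-\theta)}m\dv(z)+\frac{\epsilon(1-\theta)}{m\rho}\dv(\det f).$$
This divisor is effective since $\epsilon<a$, and it is disjoint from $\mP^\fr$. Its class is $b_\theta\eta+\epsilon(1-\theta)\kappa_m$, and so
\begin{equation}\label{split}
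\mA_\theta=\lambda+\epsilon\Lambda_\theta+B_\theta.
\end{equation}
We linearize $\mA_\theta$ by \eqref{split}: the first two terms are pulled back from $\mM$, and the canonical section of the last term is declared invariant. Let $\mZ^{ss}_\theta\subset\mZ$ be the preimage of the GIT semistable locus of $(Z,\mA_\theta)$.

Let $\gamma:\bA^1\to\mP$ be equivariant for a one parameter subgroup of $G$. We write $\mu_\theta(\gamma)$ for the order at $0$ of a nonzero invariant rational section of $\gamma^*\mA_\theta$. By Proposition \ref{proper}, every $\bG_m$-orbit in $\mZ$ extends to such a map $\bA^1\to\mZ$ after a base change $t\mapsto t^j$. The Hilbert-Mumford criterion says that $x\in\mZ^{ss}_\theta$ if and only if $\mu_\theta(\gamma)\geq0$ for all such $\gamma:\bA^1\to\mZ$ with $\gamma(1)=x$. If $\gamma(1)\in\mP^\fr$ and $\mT$ is the test configuration induced by $\gamma$, then
\begin{equation}\label{weight}
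\mu_\theta(\gamma)=\epsilon\Lambda_\theta(\mT)+\ord_0\gamma^*B_\theta\geq\epsilon\Lambda_\theta(\mT).
\end{equation}

\begin{proposition}\label{git}
For $0<\theta<1$, the locus $\mZ^{ss}_\theta$ is the preimage of $\mM_\theta$ in $\mP^\fr$.
\end{proposition}

\begin{proof}
We first show that $\mZ^{ss}_\theta\subset\mP^\fr$. If $f_1,\dots,f_\rho$ are linearly dependent, we may assume $f_\rho=0$. The subgroup ${\rm diag}(1,\dots,1,t)$ then fixes the point. It has weight zero on $\lambda$, $\Lambda_\theta$ and $\mO(\dv z)$, and nonzero weight on $\mO(\dv\det f)$, so the point is unstable. If the $f_i$ form a basis and $z=0$, the scalar matrices fix the point. They have nonzero weight only on $\mO(\dv z)$, so the point is again unstable.

Next let $x\in\mZ_\theta^{ss}$ lie over $(X,D)$, and let $\mT$ be a test configuration of $(X,D)$. A basis of $\mR_m|_{\bA^1}$ consisting of eigenvectors lifts $\mT$ to an equivariant map $\gamma:\bA^1\to\mP^\fr$ with $\gamma(1)\in Gx$. After a base change, $\gamma|_{\bG_m}$ extends to $\gamma':\bA^1\to\mZ$. By Lemma \ref{minimize},
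$$\epsilon\Lambda_\theta(\mT)=\mu_\theta(\gamma)\geq\mu_\theta(\gamma')\geq0.$$
Thus $(X,D)$ is $\theta$-semistable.

Conversely, let $x\in\mP^\fr$ lie over a $\theta$-semistable pair. Choose $\gamma:C\to\mP^\fr$ with $\gamma(0)=x$ and $\gamma(C^\circ)\subset\mZ^\circ$. After a base change, $\gamma|_{C^\circ}$ extends to $\gamma':C\to\mZ$. By \eqref{split} and Lemma \ref{two limits}, there is a test configuration $\mT$ of our pair with
$$\mA_\theta(\gamma')-\mA_\theta(\gamma)=\epsilon\Lambda_\theta(\mT)+\ord_0\gamma'^*B_\theta\geq0.$$
So equality holds in Lemma \ref{minimize}, and $x\in\mZ$. Now \eqref{weight} gives $x\in\mZ^{ss}_\theta$.
\end{proof}

The finiteness of the walls is the usual one in variation of GIT \cite{DH98,Tha96}. We need it up to the endpoint $\theta=0$, where $\mA_\theta$ need not be ample, so we recall the argument.

\begin{lemma}\label{finite}
There is a finite set $\Phi$ of affine functions of $\theta$, with rational coefficients, which has the following property. For each $x\in\mZ$ there are finitely many equivariant maps $\gamma_i:\bA^1\to\mZ$ with $\gamma_i(1)\in Gx$, such that each function $\theta\mapsto\mu_\theta(\gamma_i)$ is a positive multiple of an element of $\Phi$, and $x\in\mZ^{ss}_\theta$ if and only if $\mu_\theta(\gamma_i)\geq0$ for all $i$.
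\end{lemma}

\begin{proof}
Fix a maximal torus of $G$ and an equivariant projective embedding of $Z$. Choose a complete rational fan in the space of one parameter subgroups on whose cones no difference of two weights of the embedding changes sign. Every orbit map of the torus extends to the toric variety of this fan. So the Hilbert-Mumford weight of any point, for any linearized bundle, is linear on each cone. It is thus enough to test the points of $Gx$ against the finitely many ray generators. For each generator, the weight depends only on the connected component of the fixed locus containing the limit, and it is affine in $\theta$. These weights form $\Phi$. We choose one $\gamma_i$ for each function which occurs for $Gx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)--(3)]
By Proposition \ref{git}, $\mM_\theta=[\mZ^{ss}_\theta/G]$ is open in $\mM$ and of finite type. The GIT quotient $M_\theta$ of $(Z,\mA_\theta)$ is projective, and it is a good moduli space for this stack. On $\mP^\fr$ we have $\mA_\theta=\lambda+\epsilon\Lambda_\theta$, so this bundle descends to an ample one. This proves (1).

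Let $\theta_1<\dots<\theta_l$ be the zeros in $(0,1)$ of the nonzero elements of $\Phi$. By Lemma \ref{finite}, $\mZ^{ss}_\theta$ is constant between them, and $\mZ^{ss}_{\theta_j}$ contains the semistable loci of the two adjacent intervals. Statement (2) follows from the universal property of good moduli spaces.

For (3), note that $\mM^{\KSBA}$ is identified with the closed substack $\{f_1=\dots=f_\rho=0\}$ of $\mZ$. In particular it is separated. Let $(X,D)$ be $\theta$-semistable for $\theta\in(\theta_l,1)$. Letting $\theta\to1$, we get $\kappa(\mT)\geq0$ for all of its test configurations. Choose a basis $f$ of $H^0(X,mD)$, and let $\gamma(t)=[1:tf_1:\dots:tf_\rho]$ on the constant family. After a base change, $\gamma|_{\bG_m}$ extends to $\gamma':\bA^1\to\mZ$. As $B_1$ is supported on $\{z=0\}$, formula \eqref{weight} gives $\mu_1(\gamma)=0\leq\mu_1(\gamma')$. By Lemma \ref{minimize}, $\gamma(0)\in\mZ$, that is, $(X,D)\in\mM^{\KSBA}$.

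So $\mM_\theta$ is open in $\mM^{\KSBA}$. It is also closed, because it is universally closed over $\bC$ and $\mM^{\KSBA}$ is separated. Finally, $\mM^K\cap\mM^{\KSBA}$ is dense in $\mM^{\KSBA}$. It consists of klt pairs, and these are $\theta$-semistable since they have no nontrivial test configurations. Hence $\mM_\theta=\mM^{\KSBA}$.
\end{proof}

\section{The first chamber and K-stability}\label{sec: first}

In this section we take $m$ large. The convergence $\kappa_m\to\kappa$ is not enough to compare the first chamber with $\mM^K$, because $\kappa$ may vanish on nontrivial lc places. The following lemma deals with this difficulty.

\begin{lemma}\label{key}
Let $(X,D)\in\mM^K$. For all sufficiently large multiples $m$ of $m_0$ the following holds. For every lc place $v$ with $\kappa(v)<0$, there is an lc place $w$, possibly trivial, with $\kappa(w)=0$ and $\kappa_m(w)>\kappa_m(v)$.
\end{lemma}

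\begin{proof}
Fix a rational $c$ in the last K-moduli chamber. By \cite{LWX21}, there is a test configuration in $\mM^K$, given by a possibly trivial lc place $v_0$, whose central fiber $(X_0,D_0)$ is such that $(X_0,cD_0)$ is K-polystable. Put
$$R=\bigoplus_{m_0\mid k}H^0(X,kD),\qquad\bar R=\gr_{v_0}R=\bigoplus_{m_0\mid k}H^0(X_0,kD_0).$$
Let $\mathbb T\subset{\rm Aut}(X_0,D_0)$ be a maximal torus containing the induced $\bG_m$, and let $\mathfrak t$ be the real span of its cocharacters. The $v_0$-degree of an eigenvector in $\bar R$ of weight $\alpha$ is $\la\xi_0,\alpha\ra$ for a cocharacter $\xi_0$.

Let $\bar\alpha_k$ be the average of $\alpha/k$ over the weights of $\bar R_k$, counted with multiplicity. These averages converge to the barycenter of the Duistermaat-Heckman measure ${\rm DH}$ on $\mathfrak t^*$. The barycenter is $0$ because $\kappa$ vanishes on product test configurations of $(X_0,D_0)$. The support of ${\rm DH}$ spans $\mathfrak t^*$ because $\mathbb T$ acts faithfully.

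We may assume that $v$ is $\bZ$-valued. Put $\beta=-\kappa(v)>0$. Below, $C_1,C_2,\dots$ are positive constants which do not depend on $v$ or $m$.

\smallskip
\emph{Step 1.} Let $\chi$ be the filtration of $\bar R$ induced by $v$, so that $\kappa_k(\chi)=\kappa_k(v)$ for all $k$. We find $\xi\in\mathfrak t$ such that
\begin{equation}\label{close}
|\chi(f)-\la\xi,\alpha\ra|\leq C_1k\beta\quad\text{for every eigenvector $f\in\bar R_k$ of weight $\alpha$.}
\end{equation}
Apply $\Theta$-reductivity to the family given by $v_0$, whose general fiber carries the test configuration given by $v$. This shows that $\chi$ is the filtration of a test configuration of $(X_0,D_0)$. Thus $\chi=\min_iw_i$ for some lc places $w_i$ of $(X_0,D_0)$, and $0\leq\beta_{X_0}(w_i)\leq\beta$. The $w_i$ are $\mathbb T$-invariant, as they are toroidal on an equivariant log resolution.

Recall that the twist of an invariant valuation $w$ by $\zeta\in\mathfrak t$ takes the value $w(f)+\la\zeta,\alpha\ra$ on an eigenfunction of weight $\alpha$. The Futaki character of $(X_0,c'D_0)$ vanishes for every $c'$ in the last chamber, so twisting preserves $\beta_{X_0,c'D_0}$ \cite{XZ20}. By \eqref{beta}, it preserves both $A_{X_0,D_0}$ and $\beta_{X_0}$.

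By \cite{LXZ22}, the pair $(X_0,cD_0)$ is reduced uniformly K-stable. By \cite{XZ20}, this gives $\delta>1$ such that every invariant quasi-monomial valuation has a twist with $A_{X_0,cD_0}\geq\delta S_{X_0,cD_0}$. Let $w_i'$ be such a twist of $w_i$, say by $-\xi_i$. As $A_{X_0,D_0}(w_i')=0$, we get
$$w_i'(D_0)=A_{X_0}(w_i')\geq\delta S_{X_0}(w_i'),\quad\text{and so}\quad A_{X_0}(w_i')\leq\frac{\delta}{\delta-1}\beta.$$
For $0\ne f\in\bar R_k$ we have $0\leq w_i'(f)+kw_i'(D_0)\leq kT_{X_0}(w_i')\leq k(d+1)S_{X_0}(w_i')$. Hence $|w_i(f)-\la\xi_i,\alpha\ra|\leq C_2k\beta$ on eigenvectors.

Since $\chi\leq\min(w_1,w_i)$ and the barycenter is $0$,
$$-\beta=\kappa(\chi)\leq\int\min(\la\xi_1,\alpha\ra,\la\xi_i,\alpha\ra)\,d{\rm DH}+C_2\beta=-\frac12\int|\la\xi_1-\xi_i,\alpha\ra|\,d{\rm DH}+C_2\beta.$$
The last integral is a norm of $\xi_1-\xi_i$. So $\|\xi_1-\xi_i\|\leq C_3\beta$, and \eqref{close} holds with $\xi=\xi_1$.

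\smallskip
\emph{Step 2.} We bound $\kappa_m(v)$. The rule $\chi'(f)=\chi(f)-\la\xi,\alpha\ra+C_1k\beta$ on eigenvectors defines a non-negative, multiplicative and linearly bounded filtration of $\bar R$, with $\kappa(\chi')=(C_1-1)\beta$. By \cite[Corollary 2.10]{BJ20}, there are numbers $\delta_m\geq0$ tending to $0$ such that $\kappa_m\leq(1+\delta_m)\kappa$ for all such filtrations of $\bar R$. This gives
\begin{equation}\label{upper}
\kappa_m(v)\leq\la\xi,\bar\alpha_m\ra-\beta+\delta_mC_1\beta.
\end{equation}

\smallskip
\emph{Step 3.} We move $\xi$ to a nearby vector which gives a degeneration of $X$ itself. Fix an eigenbasis $\bar x_1=1,\bar x_2,\dots,\bar x_n$ of $\bar R_{m_0}$, and write $\bar R=\Pi/\bar J$ with $\Pi$ a polynomial ring in $n$ variables. Fix homogeneous generators $g_j$ of $\bar J$ which are eigenvectors, of weights $\alpha_j$. Fix also a graded $\mathbb T$-invariant complement $U$ of $\bar J$ in $\Pi$. These choices do not depend on $v$.

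By the definition of $\chi$, we can lift $\bar x_i$ to $x_i\in R_{m_0}$ with $v(x_i)\geq\chi(\bar x_i)$ and $x_1=1$. This gives $R=\Pi/J$ with $\ini_{\xi_0}J=\bar J$, where $\ini$ takes the terms of lowest weight. So $U\to R$ is an isomorphism, and $J$ contains elements
$$G_j=g_j+\sum_{\alpha\in I_j}g_{j,\alpha},$$
where $0\neq g_{j,\alpha}\in U$ has weight $\alpha$ and $\la\xi_0,\alpha-\alpha_j\ra>0$.

Let $\nu$ be the filtration of $R\cong U$ which assigns to an element the minimum of $\la\xi,\alpha\ra$ over its nonzero weight components. We compare $v$ and $\nu$ in the finitely many degrees of the $g_j$. By \eqref{close} and the choice of the $x_i$, the image in $R$ of a polynomial of weight $\alpha$ has $v\geq\la\xi,\alpha\ra-C_4\beta$. In particular $v\geq\nu-C_4\beta$. Take a basis $\{f_i\}$ adapted to both $v$ and $\nu$. Then each $v(f_i)-\nu(f_i)$ is at least $-C_4\beta$, and by \eqref{close} their sum is at most $C_5\beta$. Hence $v\leq\nu+C_6\beta$. Apply this to the image of $g_j$, which is also the image of $-\sum g_{j,\alpha}$. We find
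$$\la\xi,\alpha-\alpha_j\ra\geq-(C_4+C_6)\beta\quad\text{for all $j$ and all $\alpha\in I_j$.}$$

Let $\sigma\subset\mathfrak t$ be the rational polyhedral cone on which all these $\alpha-\alpha_j$ are non-negative. The distance from a point to a polyhedral cone is at most a constant times the largest violation of the defining inequalities \cite{Hof52}. There are only finitely many possibilities for the sets $I_j$, so the constant can be chosen independently of $v$. We obtain a rational $\xi'\in\sigma$ with $\|\xi'-\xi\|\leq C_7\beta$.

\smallskip
\emph{Step 4.} As $\xi'\in\sigma$, we have $\ini_{\xi_0}\ini_{\xi'}G_j=g_j$. Comparing Hilbert functions gives $\ini_{\xi_0}\ini_{\xi'}J=\bar J$. So a multiple of $\xi'$ degenerates $X$ to $X'=\operatorname{Proj}(\Pi/\ini_{\xi'}J)$, and $\xi_0$ degenerates $X'$ to $X_0$. In particular $X'$ is normal. In both degenerations $m_0\mD$ is the hyperplane section $\{x_1=0\}$, and $K_\mX+\mD\sim_\bQ0$ because the central fiber is integral. By inversion of adjunction and the openness of K-semistability \cite{BLX22}, the first degeneration is a test configuration in $\mM^K$.

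After rescaling, it gives an lc place $w$ with $\kappa(w)=0$ and
$$\kappa_m(w)=\la\xi',\bar\alpha_m\ra\geq\la\xi,\bar\alpha_m\ra-C_7\|\bar\alpha_m\|\beta.$$
By \eqref{upper}, we have $\kappa_m(w)>\kappa_m(v)$ as soon as $\delta_mC_1+C_7\|\bar\alpha_m\|<1$. This holds for all large $m$.
\end{proof}

\begin{lemma}\label{uniform}
In Lemma \ref{key}, the lower bound for $m$ can be chosen independently of $(X,D)\in\mM^K$.
\end{lemma}

\begin{proof}
We follow the method of \cite[Section 4]{BLX22}. The points of $\mM^K$ are the fibers of finitely many families $(\mX,\mD)\to S$ over smooth connected bases, each with a fiberwise log resolution $g:\mY\to\mX$ whose strata have irreducible fibers over $S$. Write $K_\mY+\mD_\mY=g^*(K_\mX+\mD)$ and $L=g^*\mD$. The lc places of a fiber are the rational toroidal valuations of the coefficient one part of $\mD_\mY$, so they are identified for all fibers. It suffices to show that the numbers $\kappa_k(v)$, for $m_0\mid k$, do not depend on the fiber. For then we need only apply Lemma \ref{key} to one fiber of each family.

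After toroidal blowups we may assume $v=\ord_E$, where $E\subset\mY$ has coefficient one in $\mD_\mY$. For small rational $u>0$, write $\mD_\mY-uL=\Gamma-F$ with $\Gamma,F\geq0$ having no common components. Then $\lfloor\Gamma\rfloor=0$, $E\subset\operatorname{Supp}\Gamma$, and $F$ is exceptional. Given $k$ and an integer $j\geq0$, take $n$ sufficiently divisible. Locally on $S$, choose a general $H\in|(nu+k)L|$ and put $\Delta=\Gamma-\frac jnE+\frac1nH$. The pair $(\mY,\Delta)$ is klt and log smooth over $S$, the divisor $\Delta$ is big over $S$, and
$$n(K_{\mY/S}+\Delta)\sim_SkL-jE+nF.$$
By the invariance of log plurigenera \cite[Theorem 1.8]{HMX13}, the number
$$h^0(\mY_s,kL_s-jE_s+nF_s)=h^0(\mY_s,kL_s-jE_s)$$
does not depend on $s$. These numbers, together with $\ord_E(L)$, determine $\kappa_k(v)$.
\end{proof}

From now on we fix $m$ as in Lemma \ref{uniform}. Let $\mV\subset\mM^K$ be the locus of pairs such that $\kappa_m(\mT)\leq0$ for every test configuration $\mT$ with central fiber in $\mM^K$. By Theorem \ref{known}(4), it is open and has a projective good moduli space.

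\begin{lemma}\label{stay}
If $(X,D)\in\mV$ and $\mT$ is a test configuration of $(X,D)$ in $\mM$ with $\kappa_m(\mT)\geq0$, then the central fiber of $\mT$ lies in $\mM^K$ and $\kappa(\mT)=\kappa_m(\mT)=0$.
\end{lemma}

\begin{proof}
Let $\chi=\min_iv_i$ be the filtration of $\mT$. Then $\kappa_m(v_i)\geq\kappa_m(\chi)\geq0$. By the definition of $\mV$, every lc place $w$ with $\kappa(w)=0$ has $\kappa_m(w)\leq0$. Lemma \ref{key} therefore forces $\kappa(v_i)=0$, and then $\kappa_m(v_i)=\kappa_m(\chi)=0$. So all the $v_i$ agree with $\chi$ on $H^0(X,mD)$.

Each $v_i$ has its central fiber in $\mM^K$, so the graded ring associated to $v_i$ on $\bigoplus_jH^0(X,jmD)$ is generated in degree one. This means that $v_i$ is the smallest multiplicative filtration with its given restriction to $H^0(X,mD)$. Hence all the $v_i$ coincide, and $\mT$ is the test configuration of $v_1$.
\end{proof}

\begin{theorem}\label{first}
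For $\theta\in(0,\theta_1)$ we have $\mM_\theta=\mV$.
\end{theorem}

\begin{proof}
Let $(X,D)\in\mV$, and let $x\in\mZ^\circ$ lie over it. Take the maps $\gamma_i$ of Lemma \ref{finite}, with induced test configurations $\mT_i$. By Lemma \ref{stay}, either $\kappa_m(\mT_i)<0$ or $\kappa_m(\mT_i)=\kappa(\mT_i)=0$. In both cases $\Lambda_\theta(\mT_i)\geq0$ for small $\theta$. By \eqref{weight} and Proposition \ref{git}, $(X,D)\in\mM_\theta$.

Conversely, let $(X,D)\in\mM_\theta$. Letting $\theta\to0$ in the first chamber, we see that $\kappa_m(\mT)\leq0$ for all of its test configurations. In particular $\mM_\theta\cap\mM^K\subset\mV$. As $\mM_\theta$ is open and $\mM^K$ is dense, there is $\gamma:C\to\mM_\theta$ with $\gamma(0)=(X,D)$ and $\gamma(C^\circ)\subset\mV$. After a base change, $\gamma|_{C^\circ}$ extends to $\gamma':C\to\mV$. Let $\mT,\mT'$ be as in Lemma \ref{two limits}(2). Then $\kappa_m(\mT')=-\kappa_m(\mT)\geq0$. By Lemma \ref{stay}, the common central fiber lies in $\mM^K$. Since $\mM^K$ is open, $(X,D)\in\mM_\theta\cap\mM^K\subset\mV$.
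\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4),(5)]
Statement (4) follows from Theorem \ref{first}. A klt pair has no nontrivial test configuration. So it lies in every $\mM_\theta$, hence also in $\mM^K$, and it is a closed point of each of these stacks. The klt pairs thus form an open substack all of whose points are closed. It is therefore saturated in each stack, and its good moduli space is a common open subspace of $M^K$ and of all the $M_\theta$. This proves (5).
\end{proof}

\section{Application to hypersurfaces}\label{sec: hyp}

In this section $\mM$ is the closure of the locus of pairs $(\bP^d,\frac{d+1}eH)$, where $H$ is a smooth hypersurface of degree $e>d+1$.

\begin{corollary}\label{hyp}
The GIT quotient of hypersurfaces of degree $e$ in $\bP^d$ is joined to $M^{\KSBA}$ by a finite chain of birational morphisms between projective good moduli spaces of pairs. Each morphism is induced by an open immersion of moduli stacks.
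\end{corollary}

\begin{proof}
For $0<c\ll1$, the GIT quotient is the K-moduli space of the pairs $(\bP^d,c\frac{d+1}eH)$ \cite{ADL24}. By \cite[Theorem 5.6]{Zho23}, finitely many walls lead from it to $M^K$. Theorem \ref{main} leads from $M^K$ to $M^{\KSBA}$. Pairs with $H$ smooth are klt at $c=1$, and they are K-stable for $0<c<1$ by interpolation. So they form a common dense open subset of all the spaces.
\end{proof}

We turn to Theorem \ref{no wall}. Let $P=\{p\in\bR^d\mid p_i\geq-1,\ \sum p_i\leq1\}$ be the anticanonical polytope of $\bP^d$. We use the toric degenerations of \cite{Ale02}. For a complete rational fan $\Sigma$ in $\bR^d$, let $X_\Sigma$ be the Proj of the following graded ring. In degree $j$ it has basis $s_p$, $p\in jP\cap\bZ^d$. The product $s_ps_q$ is $s_{p+q}$ if $p,q$ lie in a common cone of $\Sigma$, and it is $0$ otherwise. Let $D_\Sigma$ be the divisor of the degree one element $s_0$. The components of $X_\Sigma$ correspond to the maximal cones of $\Sigma$.

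We call $\Sigma$ \emph{projective} if its maximal cones are the domains of linearity of a function $u$ which is a maximum of integral linear forms. Let $\Sigma,\Sigma'$ be projective, with functions $u,u'$, and consider the toric variety
\begin{equation}\label{toric}
\mX=\operatorname{Proj}\bigoplus_{j\geq0}\ \bigoplus_{p\in jP\cap\bZ^d}\bC[x,y]\,s_p\longrightarrow\bA^2,\qquad s_p=x^{u(p)}y^{u'(p)}\mathbf z^p,
\end{equation}
where $\mathbf z^p$ is a Laurent monomial. Its reduced toric boundary is $\mD+\{xy=0\}$, where $\mD$ is the relatively ample divisor of the degree one element $s_0$. So $(\mX,\mD)$ is a family of boundary polarized Calabi-Yau pairs. Its general fiber is $\bP^d$ with its toric boundary, which lies in $\mM^K$. The fibers over the two punctured axes are $X_\Sigma$ and $X_{\Sigma'}$. The fiber over the origin is $X_{\Sigma\wedge\Sigma'}$, where $\Sigma\wedge\Sigma'$ is the common refinement. We will also use \eqref{toric} with $u'=0$.

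The obstruction comes from a piecewise linear twist of $P$. Twists of this kind appear in \cite{Pan07}.

\begin{lemma}\label{twist}
Let $d\geq3$. There are a projective fan $\Sigma_0$ and a homeomorphism $g\neq{\rm id}$ of $\bR^d$ with the following properties.
\begin{enumerate}
\item The map $g$ preserves $P$ and is the identity on a nonempty open set. On each cone of $\Sigma_0$ it is given by an element of ${\rm GL}_d(\bZ)$.
\item If $\Sigma$ is a projective fan refining $\Sigma_0$, then $g\Sigma$ is projective and $(X_\Sigma,D_\Sigma)\cong(X_{g\Sigma},D_{g\Sigma})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1,e_2,e_3$ be the standard basis of $\bR^3$ and $q_i=e_i+(1,1,1)$, with indices modulo $3$. The positive orthant is subdivided by the seven cones
$$\la q_1,q_2,q_3\ra,\qquad\la e_i,e_{i+1},q_i\ra,\qquad\la e_{i+1},q_i,q_{i+1}\ra.$$
Let $g$ be linear on each of them, with $g(e_i)=e_i$ and $g(q_i)=q_{i+1}$. The image cones form the subdivision which uses the other diagonal of each cone $\la e_i,e_{i+1},q_{i+1},q_i\ra$. On the first cone $g$ permutes the coordinates. The other six cones and their images are unimodular. So $g$ is a piecewise unimodular homeomorphism of the orthant. It fixes the boundary and preserves the sum of the coordinates. Extend it by the identity to $\bR^3$, and take the product with the identity of $\bR^{d-3}$. The resulting map preserves $P$.

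We use the following observation. Suppose a fan refines a projective fan with function $u$, and is cut out on each cone of the latter by a continuous integral piecewise linear function $u'$ which is convex on that cone. Then it is projective, with function $nu+u'$ for $n\gg0$.

Every complete rational fan has a projective refinement. Choose a projective fan $\Sigma_1$ on whose cones $g$ is linear, and a projective refinement $\Sigma_2$ of $g\Sigma_1$. By the observation, $\Sigma_0=g^{-1}\Sigma_2$ is projective. If a projective fan $\Sigma$ refines $\Sigma_0$, the observation applied to $\Sigma_2$ shows that $g\Sigma$ is projective. The isomorphism in (2) is $s_p\mapsto s_{g(p)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{no wall}]
Take $k\geq2$ such that $k(\sigma\cap P)$ is a lattice polytope for every $\sigma\in\Sigma_0$. Suppose $\mU\subset\mM$ is a finite type open substack which contains $\mM^K\cup\mM^{\KSBA}$ and has a separated good moduli space. By Theorem \ref{known}(5) and the uniqueness in Theorem \ref{stack}, a morphism ${\rm ST}_R\to\mM$ lands in $\mU$ if it does so away from the closed point. We use this for $R=\bC[t]_{(t)}$ and $t=xy$. Let $\mS$ be the set of projective fans $\Sigma$ with $(X_\Sigma,D_\Sigma)\in\mU$. The family \eqref{toric} shows that $\mS$ is closed under common refinement.

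We claim that $\Sigma_0\in\mS$. After scaling and adding a linear form, we may assume that its function $u$ is positive away from the origin. In \eqref{toric} take $u'=0$, and replace $\mD$ by $\frac1k$ times the divisor of the degree $k$ element
$$s_0+\sum_{0\ne p\in kP\cap\bZ^d}c_py^{u(p)}s_p,\qquad c_p\in\bC\text{ general}.$$
This element is invariant when $\bG_m$ acts on $x,y$ with weights $1,-1$. The fibers over $\{y=0\}$ are unchanged. So they lie in $\mM^K$ for $x\neq0$, and the fiber over the origin is $(X_{\Sigma_0},D_{\Sigma_0})$. The fibers over $\{x=0,y\neq0\}$ are $(X_{\Sigma_0},\frac1kH)$, where $H$ is a general member of $|kD_{\Sigma_0}|$. By the choice of $k$ this system is Cartier and base point free, so these fibers are KSBA stable after a small increase of the coefficient. The general fiber is $\bP^d$ with a hypersurface. We thus obtain a morphism ${\rm ST}_R\to\mM$ which lands in $\mM^K\cup\mM^{\KSBA}$ away from the closed point. The claim follows.

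As $\mU$ is of finite type, the number of maximal cones of a fan in $\mS$ is bounded. Choose $\Sigma\in\mS$ for which it is largest. Then $\Sigma$ refines every element of $\mS$, and in particular $\Sigma_0$. By Lemma \ref{twist}(2), $g\Sigma\in\mS$. It has as many maximal cones as $\Sigma$, so $g\Sigma=\Sigma$.

The map $g$ is the identity on some maximal cone of $\Sigma$. Suppose it is the identity on $\sigma$, and let $\sigma'$ share a facet with $\sigma$. Then $g\sigma'=\sigma'$. The linear map $g|_{\sigma'}$ preserves the polytope $\sigma'\cap P$, so it has finite order. It also fixes a hyperplane pointwise and preserves its two sides, so it is the identity. Passing from cone to cone, we get $g={\rm id}$, a contradiction.
\end{proof}

\end{document}
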